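\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Central configurations with separated masses]{Nondegeneracy and exact counts of central configurations with separated masses}
\author{Claude}
\date{Autonomous unpublished manuscript}

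\subjclass[2020]{70F10, 70F15, 12J25, 05A15}
\keywords{central configurations, Chazy--Wintner problem, Morse functions, non-archimedean fields, root counts.}

\begin{abstract}
We study the central configurations of the Newtonian $n$-body problem in any dimension by taking the masses in a non-archimedean field. We prove that there is a constant $C_n$ such that all central configurations are nondegenerate, and hence finite in number, whenever any two masses differ by a factor of at least $C_n$. This answers the finiteness question of Chazy and Wintner, and Smale's question on nondegeneracy, on a set of masses of logarithmic density one, for every number of bodies and in every dimension. The proof describes each configuration as a regular simplex carrying a tree of satellites. We then count the configurations by dimension and Morse index. This recovers the planar numbers of Palmore and Xia, and gives a closed formula in three-space.
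\end{abstract}

\maketitle

\section{Introduction}

Consider five bodies in $\RR^3$ with masses
\begin{equation}\label{eq:intro}
1,\quad \varepsilon,\quad \varepsilon^2,\quad \varepsilon^3,\quad \varepsilon^4 .
\end{equation}
They form a \emph{central configuration} if the gravitational acceleration of each body is the same negative multiple of its position relative to the centre of mass. We will see that for small $\varepsilon$ there are exactly $60+117+26$ of them up to similarity, of affine dimensions $1$, $2$ and $3$, and that all are nondegenerate. The aim of this paper is to prove statements of this kind for any number of bodies, in any dimension, and for all masses of different orders of magnitude.

Two classical questions stand behind this. The first goes back to Chazy \cite{Cha18} and Wintner \cite{Win41}, and its planar case is Smale's sixth problem \cite{Sma98}: is the number of central configurations finite? The second is due to Smale \cite{Sma70,Sma71}: are they all nondegenerate for almost all masses? Nondegeneracy implies finiteness and is the hypothesis under which Morse theory applies. It fails for some masses \cite{Pal75}.

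In the plane, finiteness was proved for four bodies by Hampton and Moeckel \cite{HM06}, and for five bodies with generic masses by Albouy and Kaloshin \cite{AK12}. Jensen and Leykin \cite{JL25} reproved the latter by choosing masses in a valued field. Recent preprints treat all positive masses for five and six bodies \cite{CT26,LL26a,Tom26,Six26}, and Liu and Liu \cite{LL26b} prove generic finiteness for every $n$. These results do not give nondegeneracy, and we know of no proof of generic nondegeneracy for arbitrary $n$.

Less is known outside the plane. Generic finiteness holds for configurations of dimension $n-2$ \cite{Moe01}, with an explicit exceptional set for five bodies in space \cite{HJ11}, and there are computer-assisted classifications for five and six equal masses \cite{MZ20}. We know of no published proof of finiteness in $\RR^3$ on an open set of masses for arbitrary $n$.

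The closest earlier work is that of Xia \cite{Xia91}, who counts planar central configurations by adding small masses one at a time and continuing from the restricted problem. Each new mass has to lie below a threshold that depends on the previous ones. Moeckel and Tien computed the resulting numbers, and they agree with an estimate announced by Palmore, see \cite{Alb15}. Such an iteration does not by itself reach masses like \eqref{eq:intro}. This leads to the two questions we answer.

\begin{description}
\item[Question 1] Is there a mass ratio, depending only on $n$, beyond which all central configurations in all dimensions are nondegenerate?
\item[Question 2] If so, how many are there of each dimension and Morse index?
\end{description}

\subsection{Nondegeneracy for separated masses}
Question 1 is the subject of Sections \ref{sec:structure} and \ref{sec:nondeg}. Theorem \ref{thm:main} states that \emph{there is a constant $C_n$ such that every central configuration in every $\RR^d$ is nondegenerate if any two masses differ by a factor of at least $C_n$}. Such masses have density one for the Haar measure of the torus $\RR_{>0}^n$, see Corollary \ref{cor:density}. This falls short of the classical questions as they were posed: masses of which two are comparable are not covered, and they form a set of positive Lebesgue measure.

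As in \cite{JL25,LL26b}, we take the masses in a valued field. Ours is real closed, which lets us use signs. Since no rate of decay is assumed, light bodies cannot be removed one at a time, and we determine the shape of a solution with all bodies present. We test the equations against infinitesimal rotations that fix the heaviest bodies, which removes the dominant forces exactly. The main obstacle is that a heavy body lying almost on the axis of such a rotation could outweigh the lighter body that is meant to break the symmetry. Proposition \ref{prop:simplex} rules this out by an energy estimate.

\subsection{Exact counts}
Question 2 is answered in Section \ref{sec:count}. By Theorem \ref{thm:count}, the numbers by dimension and index are those of an explicit family of increasing trees. Corollary \ref{cor:formulas} turns this into formulas. For instance, the number of central configurations of dimension three is
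\begin{equation}\label{eq:spatial}
\frac{(n-2)!}{2}\sum_{k=2}^{n-2}\binom{n-k}{2}\Big(2\cdot 3^{k-1}-\frac{3^k-2^k}{k}-2^{k-3}(k+3)\Big).
\end{equation}

\section{Preliminaries}

In this section, we set up the equations, the field in which we solve them, and the trees that will label the solutions.

\subsection{Central configurations}

\begin{notation}
Fix $n\ge2$ and $d\ge1$. For positive masses $m_1,\dots,m_n$ and distinct points $q_1,\dots,q_n\in\RR^d$, put $r_{bc}=|q_b-q_c|$ and
\[
F(q)=\sum_{b<c}m_bm_c\Big(\frac1{r_{bc}}+\frac{r_{bc}^2}{2}\Big),\qquad g(x)=(1-|x|^{-3})\,x .
\]
A \emph{solution} is a critical point of $F$, that is, a configuration with
\begin{equation}\label{eq:cc}
\sum_{c\ne b}m_c\,g(q_b-q_c)=0\qquad\text{for all } b .
\end{equation}
Its \emph{dimension} is that of its affine span. A \emph{class} is an orbit of solutions under all isometries, reflections included.
\end{notation}

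A configuration is central if and only if it has a rescaling that satisfies \eqref{eq:cc}, and this rescaling is unique. So classes correspond to central configurations up to similarity.

\begin{definition}
A solution is \emph{nondegenerate} if the kernel of the Hessian of $F$ consists of the vectors $(X(q_1),\dots,X(q_n))$ with $X$ a Killing field of $\RR^d$. Its \emph{index} is the number of negative eigenvalues of the Hessian.
\end{definition}

These agree with the usual notions for the Newtonian potential restricted to a level set of the moment of inertia $I$. Indeed, by homogeneity the Hessian of $F$ pairs the dilation vector with any vector $\xi$ to a positive multiple of $dI(\xi)$.

\subsection{Non-archimedean masses}

\begin{notation}
Let $\bR$ be the field of real sequences modulo a non-principal ultrafilter. It is real closed and non-archimedean. We write $a\lesssim b$ or $a=O(b)$ if $|a|\le Cb$ for some $C\in\RR$, and $a\asymp b$ if $a\lesssim b\lesssim a$. We write $a\ll b$ or $a=o(b)$ if $a$ is an infinitesimal multiple of $b$. In particular $o(0)=0$. If $a=O(1)$, then $\bar a$ denotes the real number with $a=\bar a+o(1)$. The same notation is used for vectors. Masses in $\bR$ are \emph{separated} if
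\[
1=m_1\gg m_2\gg\dots\gg m_n>0 .
\]
\end{notation}

The mean value theorem and the implicit function theorem apply over $\bR$ term by term.

\begin{lemma}\label{lem:constant}
Let $\Omega\subseteq\RR_{>0}^n$ be connected, and suppose that all solutions in $\RR^d$ with masses in $\Omega$ are nondegenerate. Then the number of classes of given dimension and index is finite and constant on $\Omega$.
\end{lemma}

\begin{proof}
We first recall Shub's compactness lemma \cite{Shu71}. Take a solution over $\bR$ with all $m_b\asymp1$, and let $\ell=r_{bb'}$ be its least distance. Criticality under dilation gives $\sum m_cm_{c'}(r_{cc'}^2-r_{cc'}^{-1})=0$, so all distances are $O(\ell^{-1/2})$. Suppose $\ell\ll1$, and dilate the bodies $c$ with $r_{bc}\lesssim\ell$ about $q_b$. The terms of $F$ among these bodies decrease at a rate $\asymp\ell^{-1}$, and the others change at a rate $o(\ell^{-1})$. This is impossible. Hence the solutions with $q_1=0$ and masses in a compact set form a compact set.

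By the implicit function theorem on a slice normal to the orbit, a nondegenerate class continues uniquely to nearby masses, with the same index. Its dimension cannot drop, and it cannot grow because the continuation can be carried out inside the affine span. So the classes form a finite covering of $\Omega$ on which dimension and index are locally constant.
\end{proof}

\subsection{Clusters and torques}

A \emph{cluster} of a configuration over $\bR$ is a non-empty set $D$ of bodies with $r_{bb'}\ll r_{bc}$ for all $b,b'\in D$ and $c\notin D$. Two clusters are nested or disjoint. If $D$ has diameter $\ell>0$, its \emph{children} are the classes of the relation $r_{bc}\ll\ell$. They are clusters at mutual distances $\asymp\ell$. The \emph{leader} of a cluster is its heaviest body. For separated masses, the leader carries all but an infinitesimal fraction of the mass of the cluster.

For a Killing field $X$ we have $\ip{X(x)-X(y)}{x-y}=0$. So the \emph{torque}
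\begin{equation}\label{eq:torque}
\tau_X(x,y):=\ip{X(x)}{g(x-y)}=(1-|x-y|^{-3})\ip{X(y)}{x-y}
\end{equation}
is antisymmetric in $x,y$, and it vanishes if $X(y)=0$. Summing \eqref{eq:cc} over a set $C$ of bodies with total mass $m_C$ gives the \emph{balance of $C$}:
\begin{equation}\label{eq:balance}
\sum_{b\in C}\frac{m_b}{m_C}\sum_{c\notin C}m_c\,\tau_X(q_b,q_c)=0 .
\end{equation}

\subsection{Types}

\begin{definition}\label{def:type}
A \emph{type} is obtained by placing the bodies $2,\dots,n$ in turn, each in a free \emph{slot} offered by an earlier body. Every slot has a rank, which becomes the \emph{rank} $\lambda(k)$ of its occupant $k$. The slots are as follows.
\begin{enumerate}
\item Body $1$ is a \emph{vertex} of rank $0$. A vertex of rank $\lambda$ offers one \emph{vertex slot} of rank $\lambda+1$, whose occupant is again a vertex.
\item A vertex of rank $\lambda\ge1$ also offers one \emph{antipodal slot} of rank $\lambda$.
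\item Every body $p$ offers two \emph{satellite slots} $(p,i,\pm)$ of rank $i$ for each $1\le i\le\lambda(p)$.
\end{enumerate}
The \emph{dimension} of a type is its largest rank. If this is at most $d$, the \emph{index} of the type in $\RR^d$ is $\sum_k(d-\lambda(k))$, summed over the bodies $k$ that are not vertices.
\end{definition}

\begin{example}
Body $2$ is always the vertex of rank $1$. It offers two satellite slots, an antipodal slot and a vertex slot. These are the three Euler points and the Lagrange point of the restricted three-body problem. For $n=4$ there are $12$, $11$ and $1$ types of dimensions $1$, $2$ and $3$.
\end{example}

\section{The structure of solutions}\label{sec:structure}

In this section, $q$ is a solution in $\bR^d$ with separated masses. We show that $q$ has a type, and that the type determines $q$ up to infinitesimal relative errors.

\subsection{The simplex}

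\begin{lemma}\label{lem:sun}
We have $r_{1b}=1+o(1)$ for all $b\ne1$.
\end{lemma}

\begin{proof}
Let $D\ni1$ be a cluster of diameter $\ell>0$, let $C\not\ni1$ be a child of $D$, and let $b\in C$. Use the balance of $C$ with constant fields $X$. If $D$ consists of all bodies, it gives $|r_{1b}-r_{1b}^{-2}|=o(\ell+\ell^{-2})$. As $r_{1b}\asymp\ell$, this forces $r_{1b}=1+o(1)$, and all distances are $O(1)$. For any smaller $D$ we then have $\ell\ll1$. In that case the term of body $1$ is $\asymp\ell^{-2}$ and all others are $o(\ell^{-2})$, which is impossible.
\end{proof}

Translate so that $q_1=0$. A \emph{group} is a maximal set of bodies with the same $\bar q_b$. Groups are clusters. Let $S_0$ be the set of all bodies. As long as $S_{j-1}\neq\emptyset$, let $s_j$ be its heaviest body, and put
\[
\mu_j=m_{s_j},\quad v_j=\bar q_{s_j},\quad S_j=\{b\in S_{j-1}: |\bar q_b-v_j|=1\},\quad K_j=S_{j-1}\setminus S_j .
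\]
This stops with $S_J=\emptyset$, and we set $\mu_{J+1}=0$. By Lemma \ref{lem:sun}, $K_1=\{1\}$. The points $v_1,\dots,v_J$ form a regular simplex with unit edges.

Let $L_j$ be the span of the first $j-1$ coordinate vectors, and $\pi_j$ the orthogonal projection onto $L_j^\perp$. After an isometry, $q$ is in \emph{normal position}: $q_{s_j}\in L_j$ for all $j$, and its $(j-1)$-st coordinate is positive for $j\geq2$. Put $\Sigma_0=\RR^d$, and let $\Sigma_j$ be the set of real points at distance $1$ from $v_1,\dots,v_j$. If $j\le d$, this is a sphere of radius $\rho_j=\sqrt{(j+1)/(2j)}$ with centre in $L_j$, lying in a translate of $L_j^\perp$. For $j\ge2$, let $v_j^*$ be the antipode of $v_j$ on $\Sigma_{j-1}$. Note that $|v_j-v_j^*|=2\rho_{j-1}>1$.

Let $\kk_0$ be the space of real constant fields, and for $j\ge1$ let $\kk_j$ be the space of real Killing fields vanishing on $L_j$. The values of the fields in $\kk_j$ at a point of $\Sigma_j$ fill the tangent space of $\Sigma_j$.

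\begin{proposition}\label{prop:simplex}
For $1\le j\le J$ the following hold.
\begin{enumerate}
\item[$(\mathrm a_j)$] If $j\ge2$ and $b\in K_j$, then $\bar q_b\in\{v_j,v_j^*\}$.
\item[$(\mathrm b_j)$] $\sum_{b\notin S_j}m_b|\pi_j(q_b)|=o(\mu_{j+1})$.
\end{enumerate}
In particular, $q$ has dimension $J-1$.
\end{proposition}

Statement $(\mathrm b_j)$ is used through the following lemma.

\begin{lemma}\label{lem:far}
Let $1\le i\le J$, and assume $(\mathrm b_{i-1})$ if $i\ge2$. Let $x_0\in\Sigma_{i-1}$ and $X\in\kk_{i-1}$, and put
\[
R_X(x)=\sum_{c\ne s_i,\ \bar q_c\ne x_0}m_c\,\tau_X(x,q_c).
\]
On a ball of real radius around $x_0$, the function $R_X$ and its derivatives of order at most two are $o(\mu_i)$.
\end{lemma}

\begin{proof}
All distances involved are $\asymp1$. If $c\in S_{i-1}$, then $m_c\ll\mu_i$. If $c\notin S_{i-1}$, then by \eqref{eq:torque} the term and its derivatives are $\lesssim m_c|X(q_c)|\lesssim m_c|\pi_{i-1}(q_c)|$.
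\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:simplex}]
The case $j=1$ is clear. Let $j\ge2$, and assume both statements for smaller indices.

Let $Q\subseteq S_{j-1}$ be a group at the point $x_0\ne v_j$. By Lemma \ref{lem:far}, the balance of $Q$ gives $\tau_X(x_0,v_j)=0$ for all $X\in\kk_{j-1}$. So either $|x_0-v_j|=1$, or the chord $x_0-v_j$ is normal to $\Sigma_{j-1}$ at $x_0$. In the second case $x_0=v_j^*$. This proves $(\mathrm a_j)$.

For $(\mathrm b_j)$, let $y$ be a coordinate that vanishes on $L_j$, and put $Y=\sum_cm_c|y_c|$, summed over all bodies. Fix $2\le a\le j$ and let $z$ be the $(a-1)$-st coordinate. For $b\in K_a$ we have $z_b=\pm\rho_{a-1}+o(1)$, with the sign $+$ at $v_a$ and $-$ at $v_a^*$. Put $\theta_b=y_b/z_b$, so that $\theta_{s_a}=0$. With $\omega_{bc}=m_bm_c(1-r_{bc}^{-3})$, equation \eqref{eq:cc} gives $\sum_c\omega_{bc}(z_by_c-y_bz_c)=0$. For $b\in K_a$ we rewrite this as
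\begin{equation}\label{eq:laplace}
\sum_{c\in K_a\setminus\{b\}}\kappa_{bc}(\theta_b-\theta_c)=f_b:=-\sum_{c\notin K_a}\omega_{bc}(z_by_c-y_bz_c),
\end{equation}
where $\kappa_{bc}=-\omega_{bc}z_bz_c$. A similar comparison with a coordinate of the configuration underlies Conley's computation of the index of collinear configurations \cite{Pac87}.

All $\kappa_{bc}$ are positive, and $\kappa_{bc}\asymp m_bm_cr_{bc}^{-3}$. Indeed, for $b,c$ in the same group we have $r_{bc}\ll1$ and $z_bz_c>0$. For $b,c$ in opposite groups we have $\bar r_{bc}>1$ and $z_bz_c<0$.

For $\phi\colon K_a\to\bR$ put $\cE(\phi)=\sum_{b<c}\kappa_{bc}(\phi_b-\phi_c)^2$. If $\phi_{s_a}=0$, then
\begin{equation}\label{eq:gap}
\mu_a\sum_{b\in K_a}m_b\phi_b^2\lesssim\cE(\phi),\qquad \sum_{b\in K_a}m_b|\phi_b|=o\big(\cE(\phi)^{1/2}\big).
\end{equation}
The first bound uses only the pairs that contain $s_a$. The second follows from it by Cauchy--Schwarz, since the other bodies of $K_a$ have mass $o(\mu_a)$.

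Next, by $(\mathrm b_{a-1})$ and since the bodies of $S_a$ have mass $o(\mu_a)$,
\begin{equation}\label{eq:Z}
\sum_{c\notin K_a}m_c|z_c|=o(\mu_a).
\end{equation}
For $b\in K_a$ and $c\notin K_a$ we have $r_{bc}\asymp1$. Hence $|f_b|\lesssim m_bY+o(\mu_a)m_b|\theta_b|$. Multiplying \eqref{eq:laplace} by $\theta_b$ and summing, we get $\cE(\theta)\lesssim o(\cE(\theta)^{1/2})Y+o(\cE(\theta))$. So $\cE(\theta)^{1/2}=o(Y)$, and $\sum_{b\in K_a}m_b|y_b|=o(Y)$.

Summing over $a$ gives $\sum_{b\notin S_j}m_b|y_b|=o(Y)$. The bodies of $S_j$ contribute $O(\mu_{j+1})$ to $Y$. Therefore
\begin{equation}\label{eq:Ybound}
Y\lesssim\mu_{j+1},\qquad \cE(\theta)^{1/2}=o(\mu_{j+1}),
\end{equation}
and $(\mathrm b_j)$ follows. Finally, $(\mathrm b_J)$ says that all bodies lie in $L_J$.
\end{proof}

\subsection{The satellites}

Let $j\ge2$ and $x_0\in\Sigma_{j-1}$. For $i<j$ put $u_i=x_0-v_i$, and let $e_1,\dots,e_{j-1}$ be the Gram--Schmidt orthonormalization of these unit vectors. Let $W_0=\RR^d$, and let $W_i$ be the orthogonal complement of $e_1,\dots,e_i$. Then $W_i$ is the tangent space of $\Sigma_i$ at $x_0$, and $\ip{u_i}{e_i}=\rho_i$. Let $P_i$ be the orthogonal projection onto $\RR e_i$.

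Let $X\in\kk_{i-1}$ and $w=X(x_0)\in W_{i-1}$. By \eqref{eq:torque}, the derivative of $\tau_X(\cdot,v_i)$ at $x_0$ in a direction $\xi\in\RR^d$ is
\begin{equation}\label{eq:T}
T_i(w,\xi)=\begin{cases}
3\ip{u_i}{w}\ip{u_i}{\xi}&\text{if } i<j,\\[1mm]
-\big(1-(2\rho_{j-1})^{-3}\big)\ip{w}{\xi}&\text{if } i=j\text{ and } x_0=v_j^*.
\end{cases}
\end{equation}
In the second case we used $X(v_j)=-w$. If $x_0=v_j$, we set $T_j=0$.

Now let $Q\subseteq K_j$ be a group at $x_0$. For $p\in Q$, let $D_p$ be the largest cluster in $Q$ with leader $p$, and put $\sigma_p=\sum_{c\in Q\setminus D_p}m_cr_{pc}^{-3}$. If $\sigma_p\lesssim\mu_i$, we define the real \emph{tidal form}
\[
T_i^p(w,\xi)=T_i(w,\xi)+\overline{\sum_{c\in Q\setminus D_p}\frac{m_c}{\mu_i}\ip{w}{Dg(q_p-q_c)\,\xi}}
\]
on $W_{i-1}\times\RR^d$. Note that $Dg(x)=|x|^{-3}(3xx^{\mathsf T}/|x|^2-I+o(1))$ for $|x|\ll1$.

\begin{proposition}\label{prop:sat}
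To each $p\in Q$ one can attach a rank $\lambda(p)$ and real numbers $A_i(p)>0$ and $B_i(p)\ge0$, for $1\le i\le\lambda(p)$, with the following properties.
\begin{enumerate}
\item The leader of $Q$ has rank $j-1$, with $A_i=3\rho_i^2$ and $B_i=0$.
\item For every other $k\in Q$, let $D$ be the cluster of which $D_k$ is a child, and let $p$ be its leader. Then there are $i\le\lambda(p)$ and a sign such that
\[
q_k-q_p=(\pm e_i+o(1))\,\ell_i(p),\qquad \ell_i(p):=\Big(\frac{m_p}{A_i(p)\mu_i}\Big)^{1/3}.
\]
Different bodies $k$ have different triples $(p,i,\pm)$. We have $\lambda(k)=i$ and
\[
A_i(k)=3A_i(p),\qquad B_i(k)=B_i(p)+A_i(p)>0,
\]
while $A_h(k)=A_h(p)$ and $B_h(k)=B_h(p)$ for $h<i$.
\item We have $\sigma_p\lesssim\mu_{\lambda(p)}$. For $i\le\lambda(p)$, the restriction of $T_i^p$ to $W_{i-1}\times W_{i-1}$ is the form $A_i(p)P_i-B_i(p)(I-P_i)$.
\end{enumerate}
\end{proposition}

Taking $w=e_1,e_2,\dots$ in turn, we see from (3) that for $i\le\lambda(p)+1$,
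\begin{equation}\label{eq:triangular}
T_h^p(\cdot,\zeta)=0\ \text{ for all } h<i\qquad\Longrightarrow\qquad \zeta\in W_{i-1}.
\end{equation}

\begin{proof}
We use induction from heavy to light bodies. For the leader, $\sigma_p=0$ and (3) follows from \eqref{eq:T}. Let $k$, $D$ and $p$ be as in (2), and let $C_0$ be the child of $D$ that contains $p$. Put
\[
\xi=q_k-q_p,\qquad \ell=|\xi|,\qquad \eta=\overline{\xi/\ell},\qquad \alpha=m_p/\ell^3 .
\]
Let $\lambda^+=j$ if $p$ leads $Q$, and $\lambda^+=\lambda(p)$ otherwise.

For $h\le\lambda^+$ and $X\in\kk_{h-1}$ with $X(x_0)=w$, subtract the balance of $C_0$ from that of $D_k$. The terms are as follows.
\begin{itemize}
\item The torque of $C_0$ on $D_k$ contributes $-\alpha\ip w\xi+o(\alpha\ell)$. The other terms inside $D$ come from bodies of mass $o(m_p)$ and are $o(\alpha\ell)$.
\item A body $c\in Q\setminus D$ has $\ell\ll r_{pc}\ll1$. It contributes
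\[
m_c\ip w{Dg(q_p-q_c)\xi}+o(m_cr_{pc}^{-3}\ell).
\]
If $c\in D_p$, then $c$ is lighter than $p$ and this is $o(\alpha\ell)$.
\item The bodies outside $Q$ contribute $\mu_hT_h(w,\xi)+o(\mu_h\ell)$, by Lemma \ref{lem:far}.
\end{itemize}
Dividing by $\ell$, we obtain
\begin{equation}\label{eq:tidal}
\mu_hT_h^p(w,\eta)-\alpha\ip w\eta=o(\mu_h+\alpha)\qquad\text{for all } w\in W_{h-1}.
\end{equation}

Suppose that $\alpha\ll\mu_h$ for all $h\le\lambda^+$. Then $p\ne s_j$, because $\alpha\gg m_p$. By \eqref{eq:triangular}, $\eta\in W_{\lambda(p)}$, and \eqref{eq:tidal} gives $T^p_{\lambda^+}(\eta,\eta)=0$. But $T^p_{\lambda^+}$ is negative definite on $W_{\lambda(p)}$: by \eqref{eq:T} if $p$ leads the group at $v_j^*$, and by $B_{\lambda(p)}(p)>0$ otherwise. This is a contradiction.

So there is a least $i\le\lambda^+$ with $\mu_i\lesssim\alpha$, and \eqref{eq:triangular} gives $\eta\in W_{i-1}$. Taking $h=i$ and $w=\eta$ in \eqref{eq:tidal} shows that $\alpha\asymp\mu_i$. Hence $\eta$ is an eigenvector of $T_i^p$ on $W_{i-1}$ with the positive eigenvalue $\overline{\alpha/\mu_i}$. Since $T_j\le0$, we have $i\le\lambda(p)$. By (3), $\eta=\pm e_i$ and $\overline{\alpha/\mu_i}=A_i(p)$. This is the claimed position of $k$.

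The pair $(p,i)$ determines the order of the diameter of $D$, and hence $D$. Distinct children of $D$ are at distance $\asymp\ell$, so the sign determines $k$.

Finally, split $Q\setminus D_k$ into $Q\setminus D_p$, $D_p\setminus D$ and $D\setminus D_k$. These contribute $O(\mu_i)$, $o(\alpha)$ and $\alpha(1+o(1))$ to $\sigma_k$. So $\sigma_k\lesssim\mu_i$, and
\begin{equation}\label{eq:update}
T_h^k=T_h^p\ \text{ for } h<i,\qquad T_i^k=T_i^p+A_i(p)(3P_i-I).
\end{equation}
This proves (3) for $k$.
\end{proof}

The \emph{type of $q$} is now defined as follows. Its vertices are $s_1,\dots,s_J$. The leader of the group at $v_j^*$, if there is one, occupies the antipodal slot of $s_j$. Every other body occupies the slot $(p,i,\pm)$ of Proposition \ref{prop:sat}. The type has the same dimension as $q$.

\begin{corollary}\label{cor:close}
Let $q$ and $q'$ be solutions in normal position with the same separated masses and the same type. Then $(q'_b-q'_c)-(q_b-q_c)=o(r_{bc})$ for all $b,c$.
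\end{corollary}

\begin{proof}
The type determines the points $\bar q_b$, which settles the case of different groups. Otherwise, let $D$ be the smallest cluster containing $b$ and $c$. Each body $k$ of $D$ other than the leader is a satellite of a body $p$ of $D$. So $q_b-q_c$ is a signed sum of vectors $q_k-q_p$ of length $O(r_{bc})$. The type and the masses determine each of them up to a relative error $o(1)$.
\end{proof}

\section{Nondegeneracy}\label{sec:nondeg}

In this section, we run the estimates of Section \ref{sec:structure} a second time, for variations of a solution. This gives both nondegeneracy and uniqueness within a type.

Call a vector $\dot q=(\dot q_1,\dots,\dot q_n)$ \emph{normal} if $\dot q_{s_j}\in L_j$ for all $j$. At a configuration in normal position, every vector becomes normal after subtracting a Killing field. Indeed, we first subtract a translation. For $j\ge2$, the Killing fields vanishing on $L_{j-1}$ move $q_{s_j}$ in every direction of $L_j^\perp$, and they fix $q_{s_1},\dots,q_{s_{j-1}}$.

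\begin{proposition}\label{prop:rigid}
Let $q$ be a solution in normal position with separated masses, and let $\dot q$ be a normal vector. Suppose that
\begin{enumerate}
\item[(i)] $\dot q$ lies in the kernel of the Hessian of $F$ at $q$, or
\item[(ii)] $q+\dot q$ is a solution in normal position of the same type as $q$.
\end{enumerate}
Then $\dot q=0$.
\end{proposition}

\begin{proof}
Suppose that $\nu=\max_{b\ne c}|\dot q_b-\dot q_c|/r_{bc}$ is non-zero. We may assume $\nu\ll1$, by scaling in case (i) and by Corollary \ref{cor:close} in case (ii). As $\dot q_1=0$, we have $|\dot q_b|\lesssim\nu$ for all $b$. We will show that $\nu=o(\nu)$.

\smallskip
\emph{Step 1. For $1\le j<J$ we have}
\begin{equation}\label{eq:dotb}
\sum_{b\notin S_j}m_b|\pi_j(\dot q_b)|=o(\nu\mu_{j+1}).
\end{equation}
We use induction on $j$, the case $j=1$ being clear, and the notation of the proof of Proposition \ref{prop:simplex}. A dot denotes the derivative along $\dot q$ in case (i), and the increment from $q$ to $q+\dot q$ in case (ii). Put $\dot Y=\sum_cm_c|\dot y_c|$. From \eqref{eq:laplace} we get
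\begin{equation}\label{eq:dotlaplace}
\sum_{c\in K_a\setminus\{b\}}\tilde\kappa_{bc}(\dot\theta_b-\dot\theta_c)=\dot f_b-\sum_{c\in K_a\setminus\{b\}}\dot\kappa_{bc}(\theta_b-\theta_c),
\end{equation}
where $\tilde\kappa=\kappa$ in case (i) and $\tilde\kappa=\kappa+\dot\kappa$ in case (ii). We have
\[
\dot\theta_{s_a}=0,\qquad |\dot\kappa_{bc}|\lesssim\nu\kappa_{bc},\qquad |\dot y_b|\lesssim|\dot\theta_b|+\nu|\theta_b| .
\]
For $c\notin K_a$ we have $|\dot\omega_{bc}|\lesssim\nu m_bm_c$. The induction hypothesis gives $\sum_{c\notin K_a}m_c|\dot z_c|=o(\nu\mu_a)$. Together with \eqref{eq:Z} and \eqref{eq:Ybound}, this yields
\[
|\dot f_b|\lesssim m_b(\dot Y+\nu\mu_{j+1})+o(\mu_a)\,m_b\big(|\dot\theta_b|+\nu|\theta_b|\big).
\]
Multiply \eqref{eq:dotlaplace} by $\dot\theta_b$ and sum. By \eqref{eq:gap} and Cauchy--Schwarz,
\[
\cE(\dot\theta)\lesssim o\big(\cE(\dot\theta)^{1/2}\big)(\dot Y+\nu\mu_{j+1})+o\big(\cE(\dot\theta)\big)+\nu\,\cE(\theta)^{1/2}\cE(\dot\theta)^{1/2}.
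\]
By \eqref{eq:Ybound}, $\cE(\dot\theta)^{1/2}=o(\dot Y+\nu\mu_{j+1})$. Hence $\sum_{b\in K_a}m_b|\dot y_b|=o(\dot Y+\nu\mu_{j+1})$. Sum over $a$, and note that $S_j$ contributes $O(\nu\mu_{j+1})$ to $\dot Y$. This proves \eqref{eq:dotb}.

Since $\tau_X(x,y)$ is linear in $X(y)$ in the second form of \eqref{eq:torque}, the proof of Lemma \ref{lem:far} now gives one more estimate. For fixed $x$, the derivatives along $\dot q$ of $R_X(x)$ and of its gradient are $o(\nu\mu_i)$.

In the next two steps we differentiate scalar balance identities along $\dot q$. In case (i) the derivative vanishes at $q$. In case (ii) it vanishes at some $q+t\dot q$ with $0\le t\le1$, by the mean value theorem. That configuration has the same difference vectors as $q$ up to relative errors $o(1)$, and it satisfies $(\mathrm b_j)$ by \eqref{eq:dotb}. So the same estimates apply in both cases.

\smallskip
\emph{Step 2. For all $b$ we have $\dot q_b=o(\nu)$.}
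We treat $K_1,K_2,\dots$ in order, and within $K_j$ we treat the group at $v_j$ first. For $K_1$ there is nothing to prove. Let $Q\subseteq K_j$ be a group with leader $p$, and put $\zeta=\overline{\dot q_p/\nu}$. Then $\dot q_b=\nu(\zeta+o(1))$ for all $b\in Q$.

Let $h<j$, or let $h=j$ if $Q$ lies at $v_j^*$. Then $\dot q_{s_h}=o(\nu)$ is already known. So the derivative of the balance of $Q$ for $X\in\kk_{h-1}$ is $\nu\mu_h(T_h(w,\zeta)+o(1))$, and $T_h(\cdot,\zeta)=0$. By \eqref{eq:triangular}, $\zeta\in W_{j-1}$. If $p=s_j$, then $W_{j-1}=L_j^\perp$ and $\zeta\in L_j$, so $\zeta=0$. If $Q$ lies at $v_j^*$, then $\zeta=0$ because $T_j$ is negative definite.

\smallskip
\emph{Step 3. For all $b\ne c$ we have $\dot q_b-\dot q_c=o(\nu r_{bc})$.}
Step 2 proves this for bodies in different groups. We descend through the clusters of a group $Q$. Let $D\subseteq Q$ be a cluster with at least two bodies, and assume the claim for $b\in D$ and $c\notin D$. Let $p$, $C_0$, $k$, $i$ and $\ell$ be as in the proof of Proposition \ref{prop:sat}, and put $\zeta=\overline{(\dot q_k-\dot q_p)/(\nu\ell)}$. For $b\in D_k$ and $b'\in C_0$ we have $\dot q_b-\dot q_{b'}=\nu\ell(\zeta+o(1))$. It suffices to show that $\zeta=0$, since any two children of $D$ can be compared through $C_0$.

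Let $h\le i$ and $X\in\kk_{h-1}$, and differentiate the difference of the balances of $D_k$ and $C_0$. By Step 2, the variation of $X(q_b)$ is $o(\nu)$. So the terms inside $D$ contribute
\[
\nu\ell\,A_i(p)\mu_i\big(\ip w{(3P_i-I)\zeta}+o(1)\big).
\]
A body $c\notin D$ enters through an average, over $b\in D_k$ and $b'\in C_0$, of
\[
m_c\int_0^1\partial\tau_X(x_s,q_c)\,(q_b-q_{b'})\,ds,\qquad x_s=q_{b'}+s(q_b-q_{b'}),
\]
where $\partial$ is the differential in the first argument. Differentiating the factor $q_b-q_{b'}$ and summing over $c$ gives $\nu\ell\mu_h(T_h^p(w,\zeta)+o(1))$, exactly as in the derivation of \eqref{eq:tidal}. Differentiating the factor $\partial\tau_X$ gives $o(\nu\ell\mu_h)$, for the following reasons.
\begin{itemize}
\item For $c\in Q\setminus D$, its variation is
\[
O\big(r_{pc}^{-4}|\dot x_s-\dot q_c|+r_{pc}^{-3}|\dot x_s|\big)=o(\nu r_{pc}^{-3}),
\]
and $\sum_{c\in Q\setminus D}m_cr_{pc}^{-3}\lesssim\mu_i$.
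\item For $c=s_h$, its variation is $o(\nu)$ by Step 2.
\item The remaining bodies make up $R_X$, which is covered by Lemma \ref{lem:far} and the end of Step 1.
\end{itemize}
By \eqref{eq:update}, we conclude that $T_h^k(\cdot,\zeta)=0$ for all $h\le i$. So $\zeta\in W_{i-1}$ by \eqref{eq:triangular}. On $W_{i-1}$ the form $T_i^k$ is nondegenerate, as $A_i(k)$ and $B_i(k)$ are positive. Hence $\zeta=0$.

Step 3 says that $\nu=o(\nu)$, which is absurd.
\end{proof}

\begin{theorem}\label{thm:main}
For every $n\ge2$ there is a constant $C_n>1$ with the following property. Let $m_1,\dots,m_n$ be positive real masses with $m_k\ge C_nm_{k+1}$ for all $k<n$. Then, for every $d$, all central configurations of these masses in $\RR^d$ are nondegenerate, and there are finitely many up to similarity.
\end{theorem}

\begin{proof}
First fix $d$. If no constant works, there is a sequence of degenerate solutions with $m_1=1$ and $m_{k+1}/m_k\to0$ for all $k$. It defines a degenerate solution over $\bR$ with separated masses. Put it in normal position, and take a kernel vector that does not come from a Killing field. Subtracting a Killing field gives a non-zero normal kernel vector, contrary to Proposition \ref{prop:rigid}.

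Let $C_n$ work for all $d\le n$, and let $d>n$. A solution lies in $\RR^{n-1}$ after an isometry. Its Hessian is the direct sum of the Hessian in $\RR^{n-1}$ and one copy of the form $\sum_{b<c}\omega_{bc}(y_b-y_c)^2$ for each further coordinate $y$. Nondegeneracy in $\RR^n$ says that the kernel of this form consists of the affine functions of the positions. This implies nondegeneracy in $\RR^d$. Finiteness follows from Lemma \ref{lem:constant}.
\end{proof}

\begin{corollary}\label{cor:density}
Let $\log m_1,\dots,\log m_n$ be independent and uniform in $[0,T]$. With probability at least $1-n(n-1)(\log C_n)/T$, all central configurations in all dimensions are nondegenerate and finite in number up to similarity.
\end{corollary}

\begin{proof}
Each pair of masses has ratio between $C_n^{-1}$ and $C_n$ with probability at most $2(\log C_n)/T$.
\end{proof}

\begin{remark}
The proof gives no numerical value for $C_n$. A valid value can in principle be computed, since for fixed $n$ and an integer $C$ the nondegeneracy statement for $d\le n$ is a first-order sentence about $\RR$.
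\end{remark}

\section{Counting central configurations}\label{sec:count}

In this section, we realize every type for one convenient vector of separated masses. Lemma \ref{lem:constant} then carries the count to all masses of Theorem \ref{thm:main}.

\subsection{Realizing the types}

The next proof follows Xia's method of adding one body at a time \cite{Xia91}.

\begin{proposition}\label{prop:exist}
For all $n$ and $d$ there are separated masses for which every type of dimension at most $d$ is the type of a solution in $\bR^d$ whose index is the index of the type.
\end{proposition}

\begin{proof}
The case $n=2$ is clear. Take separated masses $m_1,\dots,m_{n-1}$ as in the statement for $n-1$ bodies. Given a type with $n$ bodies, let $q$ be a solution in normal position that realizes the type obtained by deleting body $n$. We look for a zero $x$ of
\[
G(x)=\sum_{c<n}m_c\,g(x-q_c)
\]
at the place prescribed by the slot of body $n$. We test $G$ against Killing fields, using $\ip{X(x)}{G(x)}=\sum_{c<n}m_c\tau_X(x,q_c)$.

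In each case below we have a real point $x_0$ and an integer $i$. Complete $e_1,\dots,e_{i-1}$ to an orthonormal basis by a basis of $W_{i-1}$, which starts with $e_i$ when that vector is defined. Give the $r$-th basis vector the level $h=\min(r,i)$, and choose $X_r\in\kk_{h-1}$ with this vector as its value at $x_0$. Near $x_0$, the equation $G(x)=0$ is equivalent to $\ip{X_r(x)}{G(x)}=0$ for all $r$.

\smallskip
\emph{The vertex slot.} Here we work inside $L_{J+1}$, with Killing fields of that space. Take $i=J$, and let $x_0$ be the point of $\Sigma_J\cap L_{J+1}$ with positive $J$-th coordinate. By Lemma \ref{lem:far}, the $r$-th equation divided by $\mu_h$ is infinitely close in the $C^1$ norm, on a real ball, to $\tau_{X_r}(x,v_h)$. These functions vanish at $x_0$, and their differentials are given by the forms $T_h$.

\emph{The antipodal slot of $s_j$.} Take $i=j$ and $x_0=v_j^*$. As the slot is free, no body is infinitely close to $x_0$, and the same description holds.

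\emph{A satellite slot $(p,i,\pm)$.} Take $x_0=\bar q_p$ and $\ell=\ell_i(p)$, and write $x=q_p+\ell\xi$. Consider the clusters
\[
C_0=\{c: r_{pc}\ll\ell\},\qquad D=\{c:r_{pc}\lesssim\ell\}.
\]
Both lie in $D_p$. Indeed, $\ell\ll1$, and if $p$ is a satellite of $p'$ then $\ell\ll\ell_{\lambda(p)}(p')$. Since the slot is free, Proposition \ref{prop:sat} shows that any bodies of $D\setminus C_0$ lie at $\bar\xi=\mp e_i$. Subtract the balance of $C_0$ from the $r$-th equation and divide by $\mu_h\ell$. By the estimates that led to \eqref{eq:tidal}, the result is infinitely close in the $C^1$ norm, for $|\xi\mp e_i|\le1/2$, to
\[
T_h^p(w,\xi)\ \text{ if } h<i,\qquad T_i^p(w,\xi)-A_i(p)\frac{\ip w\xi}{|\xi|^3}\ \text{ if } h=i,
\]
where $w=X_r(x_0)$. These functions vanish at $\xi=\pm e_i$. Their differentials there are given by the forms in \eqref{eq:update}.

\smallskip
In all three cases, the Jacobian matrix of the limit system in the chosen basis is triangular. Its first $\lambda(n)$ diagonal entries are positive, and the remaining ones are negative. There are $d-\lambda(n)$ of the latter, except for the vertex slot, where there are none. So $G$ has a zero $x$ at the prescribed place.

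Let $\cH=DG(x)$, a symmetric matrix. As $G(x)=0$, the Gram matrix $(\ip{X_r(x)}{\cH X_s(x)})_{r,s}$, with each row divided by its $\mu_h$, is infinitely close to the triangular matrix above. This determines the signs of its leading principal minors. Hence $\cH$ is nondegenerate, of index $0$ for the vertex slot and $d-\lambda(n)$ otherwise.

Now give body $n$ the mass $m_n$, and restrict $F$ to the linear space of configurations with $q_{s_j}\in L_j$ for all vertices $s_j$ of the type. Near $(q,x)$, this space and the Killing fields span all directions, so critical points of the restriction are solutions. Divide the equations of body $n$ by $m_n$. At $m_n=0$ the Jacobian is block triangular. Its diagonal blocks are $\cH$ and the Hessian of $q$ on normal vectors, which is nondegenerate by Proposition \ref{prop:rigid}.

For all sufficiently small $m_n\in\bR_{>0}$, the implicit function theorem gives a solution as close to $(q,x)$ as we wish. It has the required type. The Schur complement of the first block in its Hessian is $m_n\cH$ up to higher order in $m_n$, so its index is that of $q$ plus that of $\cH$. There are finitely many types, so a single $m_n\ll m_{n-1}$ serves for all of them.
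\end{proof}

\begin{theorem}\label{thm:count}
Let the masses be as in Theorem \ref{thm:main}. For all $k\le d$ and all $r$, the number of central configurations in $\RR^d$ of dimension $k$ and index $r$, up to similarity, equals the number of types of dimension $k$ and index $r$ in $\RR^d$.
\end{theorem}

\begin{proof}
Take the masses of Proposition \ref{prop:exist}. Every solution has a type by Section \ref{sec:structure}. Two solutions of the same type are isometric by Proposition \ref{prop:rigid}, and every type occurs with the stated index. So the count is correct over $\bR$, and hence for almost all terms of a real sequence representing these masses. Almost all terms lie in the convex set of masses with $m_k\ge C_nm_{k+1}$ for all $k$. Now apply Lemma \ref{lem:constant}.
\end{proof}

\subsection{Formulas}

Let $N_{n,k}$ be the number of central configurations of dimension $k$ up to similarity, for masses as in Theorem \ref{thm:main}.

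\begin{corollary}\label{cor:formulas}
Put $\varphi_j(x)=(1-(j-1)x)/(1-jx)^3$. Then
\[
\sum_{n\ge2}N_{n,k}\frac{x^{n-1}}{(n-1)!}=\int_0^x\varphi_1(x_1)\int_0^{x_1}\varphi_2(x_2)\cdots\int_0^{x_{k-1}}\varphi_k(x_k)\,dx_k\cdots dx_1 .
\]
In particular,
\[
N_{n,1}=\frac{n!}{2},\qquad N_{n,1}+2N_{n,2}=(n-2)!\,\big(2^{n-1}(n-2)+1\big),
\]
and $N_{n,3}$ is given by \eqref{eq:spatial}.
\end{corollary}

\begin{proof}
Types are increasing trees, so they are counted by the usual differential equations \cite{BFS92}. Let $E_i(x)$ be the exponential generating function for the ways to place a set of bodies in and below a non-vertex slot of rank $i$. The heaviest body occupies the slot, and the others are distributed over the slots it offers. Hence $E_i'=\prod_{h\le i}E_h^2$ and $E_i(0)=1$. The solution is
\[
E_i=\frac{1-(i-1)x}{1-ix},\qquad \prod_{h\le i}E_h^2=\frac1{(1-ix)^2}.
\]
Let $V_j$ be the same series for the vertex slot of rank $j$, with $t$ marking vertices. Then $V_j(0)=1$ and
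\[
V_j'=t\,V_{j+1}E_j\prod_{h\le j}E_h^2=t\,\varphi_jV_{j+1}.
\]
The series in the statement is the coefficient of $t^k$ in $V_1$.

Call this series $\Gamma_k$. Since $\varphi_j=(E_j^2)'/2$, we find
\[
\Gamma_1'=\frac1{(1-x)^3},\qquad \Gamma_1'+2\Gamma_2'=\frac{1}{(1-x)(1-2x)^2},
\]
\[
\Gamma_3'=\frac1{2(1-x)^3}\Big(\log\frac{1-3x}{1-2x}+\frac{2x}{1-3x}-\frac{E_2^2-1}{2}\Big).
\]
The three formulas follow by extracting the coefficient of $x^{n-2}$.
\end{proof}

\begin{example}
The first values of $N_{n,k}$ are
\[
\begin{array}{c|rrrrrr}
n\backslash k&1&2&3&4&5&6\\\hline
3&3&1\\
4&12&11&1\\
5&60&117&26&1\\
6&360&1368&561&50&1\\
7&2520&18000&12183&1891&85&1
\end{array}
\]
The row $n=5$ gives the numbers claimed for the masses \eqref{eq:intro}. The first column is Moulton's count \cite{Mou10}. The number $N_{n,1}+2N_{n,2}$ counts planar configurations with mirror images kept distinct, and it is the number of Palmore and Xia. For $d=2$, the index of a type is the number of non-vertex bodies of rank $1$. This is the rule proposed in \cite{Alb15} for the indices of Xia's configurations.
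\end{example}

\begin{thebibliography}{Moe01}

\bibitem[AK12]{AK12} A. Albouy and V. Kaloshin, \emph{Finiteness of central configurations of five bodies in the plane}, Ann. of Math. 176 (2012), 535--588.

\bibitem[Alb15]{Alb15} A. Albouy, \emph{Are Palmore's ``ignored estimates'' on the number of planar central configurations correct?}, arXiv:1501.00694.

\bibitem[BFS92]{BFS92} F. Bergeron, P. Flajolet and B. Salvy, \emph{Varieties of increasing trees}, CAAP '92, Lecture Notes in Comput. Sci. 581, Springer, 1992, 24--48.

\bibitem[Cha18]{Cha18} J. Chazy, \emph{Sur certaines trajectoires du probl\`eme des $n$ corps}, Bull. Astron. 35 (1918), 321--389.

\bibitem[CT26]{CT26} Z. Chen and Z. Tong, \emph{Finiteness of planar central configurations of five bodies for all positive masses: On Smale's sixth problem}, arXiv:2610.16107.

\bibitem[HJ11]{HJ11} M. Hampton and A. Jensen, \emph{Finiteness of spatial central configurations in the five-body problem}, Celestial Mech. Dynam. Astronom. 109 (2011), 321--332.

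\bibitem[HM06]{HM06} M. Hampton and R. Moeckel, \emph{Finiteness of relative equilibria of the four-body problem}, Invent. Math. 163 (2006), 289--312.

\bibitem[JL25]{JL25} A. Jensen and A. Leykin, \emph{Smale's 6th problem for generic masses}, J. Exp. Math. 1 (2025), arXiv:2301.02305.

\bibitem[LL26a]{LL26a} K. Liu and Y. Liu, \emph{Finiteness of planar central configurations of five bodies with positive masses}, arXiv:2610.28168.

\bibitem[LL26b]{LL26b} K. Liu and Y. Liu, \emph{Generic finiteness of planar central configurations in the Newtonian $N$-body problem}, arXiv:2612.21783.

\bibitem[Moe01]{Moe01} R. Moeckel, \emph{Generic finiteness for Dziobek configurations}, Trans. Amer. Math. Soc. 353 (2001), 4673--4686.

\bibitem[Mou10]{Mou10} F. R. Moulton, \emph{The straight line solutions of the problem of $n$ bodies}, Ann. of Math. 12 (1910), 1--17.

\bibitem[MZ20]{MZ20} M. Moczurad and P. Zgliczy\'nski, \emph{Central configurations in the spatial $n$-body problem for $n=5,6$ with equal masses}, Celestial Mech. Dynam. Astronom. 132 (2020).

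\bibitem[Pac87]{Pac87} F. Pacella, \emph{Central configurations of the $N$-body problem via equivariant Morse theory}, Arch. Rational Mech. Anal. 97 (1987), 59--74.

\bibitem[Pal75]{Pal75} J. I. Palmore, \emph{Classifying relative equilibria. II}, Bull. Amer. Math. Soc. 81 (1975), 489--491.

\bibitem[Shu71]{Shu71} M. Shub, \emph{Appendix to Smale's paper: Diagonals and relative equilibria}, Manifolds--Amsterdam 1970, Lecture Notes in Math. 197, Springer, 1971, 199--201.

\bibitem[Six26]{Six26} \emph{Finiteness of central configurations of six bodies in the plane for all positive masses}, preprint, arXiv:2612.44272.

\bibitem[Sma70]{Sma70} S. Smale, \emph{Topology and mechanics. II. The planar $n$-body problem}, Invent. Math. 11 (1970), 45--64.

\bibitem[Sma71]{Sma71} S. Smale, \emph{Problems on the nature of relative equilibria in celestial mechanics}, Manifolds--Amsterdam 1970, Lecture Notes in Math. 197, Springer, 1971, 194--198.

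\bibitem[Sma98]{Sma98} S. Smale, \emph{Mathematical problems for the next century}, Math. Intelligencer 20 (1998), no. 2, 7--15.

\bibitem[Tom26]{Tom26} T. S. Tomar, \emph{Smale's sixth problem for five bodies in the plane, with a proof formalized in Lean}, arXiv:2610.13100.

\bibitem[Win41]{Win41} A. Wintner, \emph{The Analytical Foundations of Celestial Mechanics}, Princeton University Press, 1941.

\bibitem[Xia91]{Xia91} Z. Xia, \emph{Central configurations with many small masses}, J. Differential Equations 91 (1991), 168--179.

\end{thebibliography}

\end{document}
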